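# Gaussian behaviour of deterministic eigenfunctions in dimension two and application to Hermite bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Berry's random wave conjecture for the magnetic Laplacian at the critical energy, on every closed hyperbolic surface. It holds for all eigenfunctions in a window containing polynomially many eigenvalues, without randomisation or arithmetic assumption. We also prove that no eigenbasis of the planar harmonic oscillator has sup norms $O(\lambda^{-1/2})$, so the logarithm in the bound for random Hermite bases cannot be replaced by a constant. Both proofs rest on a criterion which forces an ergodic solution of the planar Helmholtz equation to be Gaussian.

## 1. Introduction and results

### 1.1. Introduction

Random combinations of eigenfunctions are well understood. They equidistribute, and their sup norm exceeds their typical size by a factor $(\log\lambda)^{1/2}$. This is due to Burq–Lebeau [BL] on compact manifolds, and to Poiret–Robert–Thomann [PRT] and Robert–Thomann [RT] for confining potentials.

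Two questions arise when the randomisation is removed. Do true eigenfunctions of an ergodic system look like random ones, as Berry [Be] predicted? Can a well chosen basis avoid the logarithm? We answer each question for a two-dimensional Schrödinger operator.

**Spectral setting.** The first operator lives on a closed oriented hyperbolic surface. Let $Y=\Gamma_0\backslash PSL_2(\mathbb R)$ be its unit tangent bundle, with the Liouville probability measure. Let $X_1,X_2$ be the horizontal vector fields and $r_\theta$ the rotation of the fibres. A function has *weight* $k$ if $u(gr_\theta)=e^{ik\theta}u(g)$. On such functions,
$$H_k=-X_1^2-X_2^2$$
is the Schrödinger operator with constant magnetic field $k$. The classical flow is periodic below the energy $k^2$ and Anosov above it. At this critical energy it is the horocycle flow.

The second operator is $-\Delta+|x|^2$ on $\mathbb R^2$. Its eigenvalue $\lambda_n=2n+2$ has an eigenspace $\mathcal E_n$ of dimension $n+1$.

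**Probabilistic setting.** A *system* is an ergodic measure preserving action $(T_z)$ of $\mathbb R^2$ on a standard probability space $(X,\mu)$. A *wave* is a function $w\in L^2(X)$ whose spectral measure $\sigma_w$ is carried by the unit circle and has no atom. Waves form a Hilbert space $\mathcal W$, and the field $z\mapsto w(T_zx)$ solves $\Delta U+U=0$.

*Berry's wave* is the centred complex Gaussian field $\Psi$ with $\mathbb E\,\Psi(y)\overline{\Psi(y')}=J_0(|y-y'|)$ and $\mathbb E\,\Psi(y)\Psi(y')=0$.

### 1.2. Main results of the paper

#### 1.2.1. Berry's conjecture at the critical energy

**Theorem 1.1.** *Every closed oriented hyperbolic surface has a constant $c>0$ with the following property. Let $u_k$ have weight $k$, with*
$$H_ku_k=E_ku_k,\qquad k^2<E_k\le k^2+k^c,\qquad \|u_k\|_{L^2(Y)}=1 .$$
*If $g$ is uniformly distributed in $Y$, then the field*
$$y\longmapsto u_k\big(g\exp((y_1X_1+y_2X_2)/k)\big)$$
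*converges in law to $\Psi$ in $C^\infty(\mathbb R^2)$ as $k\to\infty$.*

This is the form given to Berry's conjecture by Ingremeau [In] and Abert–Bergeron–Le Masson [ABL]. By Weyl's law, the window contains about $k^c$ eigenvalues.

In particular, $|u_k|^2$ is asymptotically exponentially distributed, and $\|u_k\|_\infty\to\infty$. The proof also bounds $\|u_k\|_4$, so $\|u_k\|_p^p\to\Gamma(1+p/2)$ for $p<4$.

Equidistribution at the critical energy is due to Zelditch [Ze] and Charles–Lefeuvre [CL], and an improved sup norm bound to Chabert–Lefeuvre [ChL]. Bernstein–Reznikov [BR] bounded $\|u_k\|_4$ when $E_k-k^2$ is fixed. Gaussian limits of true eigenfunctions have been obtained from arithmetic on the flat torus [Bo, In], and from the randomness of the operator on regular graphs [BS].

#### 1.2.2. Bases of Hermite functions

A normalised element of $\mathcal E_n$ is concentrated in a disc of radius $\lambda_n^{1/2}$, so its sup norm is at least $c\lambda_n^{-1/2}$. Random bases achieve $C\lambda_n^{-1/2}(\log\lambda_n)^{1/2}$ by [PRT, Theorem 1.3], where the logarithm is expected to be unavoidable.

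**Theorem 1.2.** *As $n\to\infty$,*
$$\min_{(\varphi_j)}\ \max_{0\le j\le n}\ \lambda_n^{1/2}\|\varphi_j\|_{L^\infty(\mathbb R^2)}\longrightarrow+\infty ,$$
*the minimum being taken over all orthonormal bases of $\mathcal E_n$.*

By contrast, the spheres $S^d$ with $d\ge3$ have uniformly bounded eigenbases [HWZZ].

#### 1.2.3. A criterion for Gaussianity

The common tool is the following.

**Theorem 1.3.** *Let $w$ be a wave with $\iint|\omega-\omega'|^{-\alpha}d\sigma_w\,d\sigma_w<\infty$ for some $\alpha>0$. Then the real and imaginary parts of $(w\circ T_z)_z$ form a centred Gaussian family.*

Foiaş and Strătilă [FS] proved a statement of this kind for spectral measures on Kronecker sets. A circle is far from being Kronecker, and our proof is different. The analogue for a parabola is false, as the limits of theta sums show [Ma].

**Remark 1.4.** The method gives no rate in Theorem 1.2. It does not settle Berry's conjecture for the Laplace–Beltrami operator, nor the existence of bounded spherical harmonics on $S^2$.

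### 1.3. Plan of the paper

Section 2 turns a counterexample to Theorem 1.3 into a system with a Lie group of symmetries. Section 3 shows that this system has too few patterns to exist. As in Ratner's work [Ra], the idea is that nearby orbits can only separate along symmetries. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. Both use an $L^4$ estimate proved in the appendix.

## 2. Symmetries of a non-Gaussian wave

Real linear combinations of translates of $\operatorname{Re}w$ and $\operatorname{Im}w$ satisfy the hypothesis of Theorem 1.3. By restricting their spectral measures to sets where the $\alpha$-potential is bounded, we approximate them in $L^2$ by real waves $u$ for which $\sigma=\sigma_u$ satisfies
$$\sigma(I)\le C|I|^\alpha\quad\text{for all arcs } I.\tag{2.1}$$
In Sections 2 and 3 we assume that such a $u$ is not a Gaussian variable, and derive a contradiction. The norm $\|\cdot\|$ is that of $L^2(X)$.

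### 2.1. Products of waves

**Lemma 2.1.** *There is an absolute constant $C$ such that, for waves in any system,*
$$\operatorname{Var}\Big(\sum_i w_iw_i'\Big)\le C\Big\|\sum_i w_i\otimes w_i'\Big\|^2 .$$
*In particular $\|w\|_4\le C\|w\|$.*

*Proof.* Take a Whitney decomposition of $\{\omega\ne\pm\omega'\}$ into products $I\times J$ of arcs of length $\theta\asymp\operatorname{dist}(I,J\cup-J)$. Suppose first that all $w_i$ have spectrum in $I$ and all $w_i'$ in $J$.

Let $\chi_R$ be a rescaling of a Schwartz function with compact Fourier support, adapted to an $R/\theta\times R$ rectangle whose long side has its direction in $I$. Put $f_i=\chi_R\,w_i(T_\cdot x)$ and $f'_i=\chi_R\,w'_i(T_\cdot x)$. Their Fourier transforms live in curved strips of width $C\theta/R$. Translates of these strips cross at an angle $\asymp\theta$, hence in an area $\le C\theta/R^2$. Plancherel and Cauchy–Schwarz give
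$$\Big\|\sum f_if_i'\Big\|_{L^2(\mathbb R^2)}^2\le C\frac\theta{R^2}\sum_{i,j}\langle f_i,f_j\rangle\langle f_i',f_j'\rangle .$$
Multiply by $\theta/R^2$ and let $R\to\infty$. The ergodic theorem gives the claim in this case.

The sets $I+J$ have bounded overlap, and the spectral measures have no atom. So multiplication extends from the Whitney pieces to a bounded operator $B:\mathcal W\otimes\mathcal W\to L^2$. It remains to see that $ww'-B(w\otimes w')$ is constant.

This difference is the $L^1$ limit of $\sum w_Iw'_J$, taken over short arcs with $I$ adjacent or equal to $\pm J$. If $w,w'$ have disjoint spectra, the limit has spectrum $\{0\}$ and is constant. Taking $w'=\bar w$ with $w$ on a short arc gives the $L^4$ bound. In general, the terms with $I$ near $J$ have boundedly overlapping spectra. The squared norm of their sum is then at most $C\sum\|w_I\|^2\|w'_J\|^2$, which tends to $0$. ∎

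Let $A_\rho$ be the average of $T_z$ over $|z|\le\rho$. If $\sigma_w,\sigma_{w'}\le C\sigma$, then the lemma and (2.1) give
$$\operatorname{Var}A_\rho(ww')\le C\iint(1+\rho|\omega+\omega'|)^{-2}d\sigma\, d\sigma\le C\rho^{-\alpha}.\tag{2.2}$$

### 2.2. An extremal wave

A *copy* of a wave is a wave, in any system, whose field has the same law.

**Lemma 2.2.** *There are a real wave $v\ne0$ with $\sigma_v\le C\sigma$, and $\varepsilon_0>0$, with the following property. For every copy $v_0$ of $v$, in any system, there is a space $E\subset\mathcal W$ of dimension at most $C$ such that*
$$\|v_1-v_2\|\le C\|\mathrm{pr}_E(v_1-v_2)\|\tag{2.3}$$
*for all copies $v_1,v_2$ within distance $\varepsilon_0$ of $v_0$.*

*Proof.* After rescaling $u$ and $\sigma$, we have $e^{\|u\|^2/2}\mathbb Ee^{iu}\neq1$. So for some $b$ and $\varepsilon>0$, the functional
$$\mathcal J(v)=e^{\|v\|^2/2}\,\mathbb E\cos(v+b)-\varepsilon\|v\|^2$$
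satisfies $\mathcal J(u)>\mathcal J(0)$. Maximise $\mathcal J$ over all systems and all real waves with $\sigma_v\le\sigma$.

The supremum is attained. Indeed, the fields of a maximising sequence are tight in $C^\infty(\mathbb R^2)$. The $L^4$ bound lets their covariances and the estimate (2.2) pass to a limit. Almost all ergodic components of the limit therefore have the same spectral measure, which is $\le\sigma$. One of them is a maximiser $v$, and $v\ne0$.

The constraint $\sigma_v\le\sigma$ is convex. So two copies in one system satisfy the first order condition $\mathbb E[(f(v_1)-v_1)(v_2-v_1)]\le0$, where
$$f(t)=(2\varepsilon)^{-1}e^{\|v\|^2/2}\big(t\,\mathbb E\cos(v+b)-\sin(t+b)\big).$$
Note that $\mathbb Ef'(v)=0$. Add the symmetric inequality and put $d=v_1-v_2$:
$$\|d\|^2\le\mathbb E[(f(v_1)-f(v_2))d]\le\mathbb E[f'(v_0)d^2]+C\varepsilon_0\|d\|_4^2 .$$
By Lemma 2.1, $\mathbb E[f'(v_0)d^2]=\langle Kd,d\rangle$ with $K$ self-adjoint and $\|K\|_{HS}\le C$. For small $\varepsilon_0$ we get $\langle Kd,d\rangle\ge\frac12\|d\|^2$. Let $E$ be the spectral subspace of $K$ for $[\frac14,\infty)$. ∎

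### 2.3. A Lie group of symmetries

We write $gw=w\circ g$. A *self-joining* is an invariant measure on $X\times X$ with both marginals $\mu$.

**Proposition 2.3.** *There are a system $X$ generated by its waves, a Lie group $G$ of automorphisms of $X$ with $T$ in its centre, a finite tuple $\mathbf w$ of real waves which are smooth vectors for $G$, and $\varepsilon_1>0$, such that:*

1. *the spectral measures of $\mathbf w$ and of each of its derivatives are $\le C\sigma$;*
2. *$\mathbf w$ has trivial stabiliser, and $\{g:\|g\mathbf w-\mathbf w\|\le\varepsilon_1\}$ is compact;*
3. *every ergodic self-joining with $\int|\mathbf w(x)-\mathbf w(y)|^2\le\varepsilon_1^2$ is the graph of an element of $G$.*

*Proof.* **Saturation.** We use a maximality argument in the spirit of sated extensions [Au]. By (2.3), the number of $\delta$-separated copies in an $\varepsilon_0$-ball around a copy is bounded independently of the system. Build a tower of ergodic extensions which maximises these numbers one after another, for all rational $\delta$ and a countable dense set of centres. Pass to the inverse limit.

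Let $\mathcal S_1$ be the set of copies reachable from $v$ by steps of length $<\varepsilon_0$. By maximality, $\mathcal S_1$ does not grow in any further ergodic extension.

Let $G_1$ be the group of automorphisms of the factor generated by $\mathcal S_1$ which commute with $T$ and preserve $\mathcal S_1$. Consider an ergodic self-joining of this factor, lifted to the inverse limit. If the two images of $\mathcal S_1$ are at distance $<\varepsilon_0$, they coincide. The joining is then the graph of an element of $G_1$. Joinings which identify two given copies show that $G_1$ is transitive on $\mathcal S_1$.

If $\|gv-v\|\le\varepsilon_0/2$, then for each $v'\in\mathcal S_1$ the vectors $g^{\pm1}v'$ stay in a compact set, by (2.3) applied along a chain. Hence these $g$ form a compact set for the strong topology. So $G_1$ is locally compact, and its orbit maps onto $\mathcal S_1$ are open.

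**Passage to a Lie group.** By the Gleason–Yamabe theorem [Ta], an open subgroup $G_2\subset G_1$ has arbitrarily small compact normal subgroups $K$ with $G_2/K$ a Lie group. For $k\in K$, the vector $kv-v$ is orthogonal to the $K$-invariant vectors. When $K$ is small, these approximate the unit ball of $E$, so (2.3) forces $kv=v$.

Thus $K$ fixes the open orbit $G_2v$, which is a manifold. Let $\mathcal S$ be the connected component of $v$ in $\mathcal S_1$; it is open. Let $X$ be the factor generated by $\mathcal S$, and $G$ the group induced on $X$ by the stabiliser of $\mathcal S$. Then $G$ is a Lie group, and property 3 holds with $v$ in place of $\mathbf w$.

The stabiliser of $v$ in $G$ is a compact Lie group. So some finite tuple $\mathbf v=(v,\dots)$ in $\mathcal S$ has trivial stabiliser. Take $\mathbf w=\int\chi(g)\,g\mathbf v\,dg$, with $\chi$ a smooth probability density concentrated near $1$. Its stabiliser lies in a small neighbourhood of $1$, so it is trivial. The other properties are inherited from $\mathbf v$. ∎

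We are free to decrease $\varepsilon_1$.

Let $\mathcal W^\infty$ be the Fréchet space of smooth vectors in $\mathcal W$. Choose a dense sequence $(w_i)$ in it which includes $\mathbf w$, and identify $x$ with the functions $g\mapsto w_i(gx)$. Then $X$ becomes the support of a measure on $C^\infty(G)^{\mathbb N}$, and $G$ acts continuously. The space $\mathcal D$ spanned by the $w_i$ and their derivatives consists of continuous functions. By Lemma 2.1 and Sobolev's inequality,
$$W_L(x)=\sup_{g\in L}\,(|\mathbf w|+|\nabla\mathbf w|)(gx)$$
belongs to $L^4$ for each compact $L\subset G$.

### 2.4. Enlarging the group of translations

Let $\mathfrak t\subset\mathfrak g$ be the Lie algebra of $T$. Let $\mathfrak n\supset\mathfrak t$ be an abelian subalgebra with basis $(e_i)$. Write $N=\exp\mathfrak n$, let $Z$ be its centraliser in $G$, and let $\mathfrak z$ be the Lie algebra of $Z$. Let $\mathcal I$ be the ideal of complex polynomials in the $e_i$ which act as zero on $\mathcal W^\infty$.

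A *derivation* is a linear map $A:\mathfrak n\to\mathfrak z$ such that
$$\sum_i(\partial_ip)\,A(e_i)=0\ \text{ on }\mathcal W^\infty,\qquad\text{for all }p\in\mathcal I .$$
A *$k$-derivation* is a multilinear map $\mathfrak n^k\to\mathfrak z$ which is a derivation in each variable. For $\eta\in\mathfrak n^*$, put $\partial_\eta p=\sum\eta(e_i)\partial_ip$.

The derivations with values in $\mathfrak n$ form the Lie algebra of $\mathcal H_1=\{h\in GL(\mathfrak n):h\mathcal I=\mathcal I\}$. This group preserves
$$\Sigma=\{\xi\in\mathfrak n^*:p(i\xi)=0\text{ for all }p\in\mathcal I\},$$
which contains the spectrum of $N$ on $\mathcal W$ and therefore spans $\mathfrak n^*$.

Let $\mathfrak b$ be the space of elements of $\mathfrak n$ which are bounded on $\Sigma$. If $e_1,e_2$ generate $T$, then $e_1^2+e_2^2+1\in\mathcal I$, so $\mathfrak t\subset\mathfrak b$. This is where the circle differs from the parabola. The supremum over $\Sigma$ is an invariant norm on $\mathfrak b$, and hence
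$$\mathcal H_1\text{ preserves a scalar product on }\mathfrak b.\tag{2.4}$$

**Proposition 2.4.** *One can choose $\mathfrak n$ so that:*

(a) *for each $\eta\neq0$, the operators $\partial_\eta p$, $p\in\mathcal I$, have no common kernel in $\mathcal W$;*

(b) *property 3 of Proposition 2.3 holds for ergodic self-joinings of the action of $N$, with graphs of elements of $Z$;*

(c) *every $2$-derivation vanishes, and every derivation takes its values in $\mathfrak n$.*

*Proof.* Choose $\mathfrak n$ of maximal dimension subject to (a), (b) and

(d) for $l\ge2$, an $l$-derivation which vanishes on $\mathfrak t^l$ is zero.

The algebra $\mathfrak t$ satisfies these three conditions.

Put $e_\pm=e_1\pm ie_2$, so that $e_+e_-=-1$. Every derivation satisfies $A(e_-)=e_-^2A(e_+)$. On $\mathfrak t^k$, a $k$-derivation $B$ is therefore symmetric, with values $e_-^{2j}B(e_+,\dots,e_+)$ for $0\le j\le k$. These operators are all zero or linearly independent, because $e_-$ has no eigenvector.

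By (d), there is thus a largest order $k$ of a nonzero $k$-derivation, unless there is none, in which case we are done. Let $\mathfrak m$ be the span of the values of all $k$-derivations. It is invariant under $\operatorname{Ad}Z$. It is abelian, because the commutator of two $k$-derivations is a $2k$-derivation. We check that $\mathfrak n'=\mathfrak n+\mathfrak m$ satisfies (a), (b) and (d). Its ideal contains the polynomials
$$q=\sum_i(\partial_ip)\,B(e_i,n_2,\dots,n_k),\qquad p\in\mathcal I,\tag{2.5}$$
and their analogues in the other variables of $B$.

*Condition (a).* Only the case $\eta|_{\mathfrak n}=0$ needs proof. Then $\eta_1=\eta\circ B(\cdot,n_2,\dots,n_k)$ is nonzero for some choice of $B$ and the $n_j$, and $\partial_\eta q=\partial_{\eta_1}p$.

*Condition (d).* Suppose that an $l$-derivation $\beta\ne0$ of $\mathfrak n'$ vanishes on $\mathfrak t^l$, and hence on $\mathfrak n^l$. Choose a nonzero component of $\beta$ with the least number $j\ge1$ of arguments in $\mathfrak m$, the others being in $\mathfrak n$. In each of these $j$ variables, $\beta$ is a derivation $D$ which kills $\mathfrak n$. Applying $D$ to (2.5) shows that $D\circ B$ is a $k$-derivation of $\mathfrak n$. So substituting $k$-derivations in the $j$ variables gives a nonzero multi-derivation of $\mathfrak n$ of order $l-j+jk>k$. This is impossible.

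*Condition (b).* Let $U$ be a neighbourhood of $1$ such that $UU^{-1}$ contains no nontrivial subgroup. Take an $N'$-ergodic joining with $\int|\mathbf w(x)-\mathbf w(y)|^2$ small. More than half of its $N$-ergodic components are graphs of elements of $U$. By ergodicity, almost all are graphs of elements $g\in Z$, and the law of $g$ is ergodic under conjugation by $\exp\mathfrak m$.

For $a\in\mathfrak m$ we have $e^age^{-a}=e^{a-\operatorname{Ad}_ga}g$. This lies in $U$ for a set of $a$ of density $>\frac12$, whose difference set is all of $\mathfrak m$. So the subgroup $\exp((1-\operatorname{Ad}_g)\mathfrak m)$ lies in $UU^{-1}$ and is trivial. Thus $g$ centralises $N'$, and its law is a point mass.

By maximality, $\mathfrak m\subset\mathfrak n$. Suppose that $k\ge2$. Freezing $k-2$ variables gives a $2$-derivation $\beta$ with values in $\mathfrak n$, nonzero and symmetric on $\mathfrak t^2$. By (2.4), the form $\langle\beta(a,b),c\rangle$ on $\mathfrak b^3$ is antisymmetric in $(a,c)$ and in $(b,c)$. It is then antisymmetric in $(a,b)$, a contradiction. Hence $k=1$. ∎

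We fix this $\mathfrak n$. The closure $\overline N$ is the product of some $\mathbb R^l$ and a torus. We have $l\ge1$, since waves have continuous spectrum. Let $\mathrm p:\mathfrak n\to\mathbb R^l$ be the resulting surjection, viewed as an orthogonal projection, and let $\mathfrak k$ be its kernel.

Let $\mathcal H=\{h\in\mathcal H_1:h|_{\mathfrak k}=1\}$. Each $h\in\mathcal H$ induces a map $\bar h$ of $\mathbb R^l$. By (2.4), $(h-1)\mathfrak b$ lies in the orthogonal complement of $\mathfrak b\cap\mathfrak k$ in $\mathfrak b$, where $\mathrm p$ is injective. So
$$\big|(h-1)|_{\mathfrak t}\big|\le C|\bar h-1|.\tag{2.6}$$

## 3. Proof of Theorem 1.3

### 3.1. How nearby orbits separate

An $N$-invariant self-joining defines a contraction $M$ of $\mathcal W$, commuting with $N$, by $\langle Mw,w'\rangle=\int w(y)\overline{w'(x)}$.

Let $\mathcal M$ be the set of measurable families $(M(n))_{n\in\mathfrak n}$ of operators of *ergodic* joinings such that $d(n)=M(n)w$ satisfies, for every $w\in\mathcal W$, the transport equations
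$$\sum_i\frac{\partial}{\partial n_i}\big\langle d(n),(\partial_ip)^*w'\big\rangle=0,\qquad p\in\mathcal I,\ w'\in\mathcal W^\infty.\tag{3.1}$$
This set is stable under dilations of $n$. By Leibniz' rule it is also stable under multiplication by $ge^{An}$, where $g\in Z$ and $A$ is a derivation.

**Lemma 3.1.** *If $M\in\mathcal M$ and $\int_{|n|\le1}\|M(n)\mathbf w-\mathbf w\|^2dn$ is small enough, then $M(n)=ge^{An}$ almost everywhere. Moreover $(g,A)\to(1,0)$ as the integral tends to $0$.*

*Proof.* Let $\gamma$ be the standard Gaussian measure on $\mathfrak n$.

**Compactness.** We first show that, for fixed $w'$, the map $d\mapsto\langle d,w'\rangle$ is compact from the solutions of (3.1) in $L^2(\gamma;\mathcal W)$ to $L^2(\gamma)$.

Let $P_\xi$ be the orthogonal projection onto $\{\eta:\partial_\eta p(i\xi)=0\ \text{for all } p\in\mathcal I\}$. Equation (3.1) says that the $m$-th Hermite coefficient $d_m\in(\mathfrak n^*)^{\otimes m}\otimes\mathcal W$ satisfies $P_\xi^{\otimes m}d_m=d_m$ in the spectral representation of $N$. Hence
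$$|\langle d_m,w'\rangle|^2\le\|Q_m\|\,\|d_m\|^2,\qquad Q_m=\int P_\xi^{\otimes m}\,d\varsigma(\xi),$$
where $\varsigma$ is the spectral measure of $w'$ under $N$.

Put $s=\dim\mathfrak n$. By (a), the ranges of $P_{\xi_1},\dots,P_{\xi_s}$ have trivial intersection for $\varsigma^{\otimes s}$-almost every tuple. Thus
$$\|Q_m\|^s\le\int\|P_{\xi_1}\cdots P_{\xi_s}\|^md\varsigma^{\otimes s}\longrightarrow0,$$
which proves compactness.

**Linearisation.** Put $\delta(M)=\|M\mathbf w-\mathbf w\|_{L^2(\gamma)}$, and suppose that $\delta(M_j)\to0$. Minimise $\delta(ge^{An}M_j)$ over a compact neighbourhood of $(1,0)$. The minimisers tend to $(1,0)$. Replace $M_j$ by the minimising product. We claim that $\delta_j=\delta(M_j)$ is zero for large $j$, which means $M_j\equiv1$.

Otherwise put $d_j=(M_j\mathbf w-\mathbf w)/\delta_j$ along a subsequence. By (b), for each $n$ either $M_j(n)$ is an element of $Z$ close to $1$, or
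$$\langle\mathbf w-M_j(n)\mathbf w,\mathbf w\rangle\ge\varepsilon_1^2/2 .$$
In both cases, $\|d_j(n)\|$ is controlled by the projection of $d_j(n)$ on the finite-dimensional space $\mathfrak z\mathbf w+\mathbb R\mathbf w$. Also $\|M_j(n)w-w\|\le C_w\delta_j\|d_j(n)\|$ for $w\in\mathcal W^\infty$. By compactness, the functions $\|d_j\|^2$ are uniformly integrable.

Let $a_j=\delta_j^{-1}\log M_j$ where $\|d_j\|\le\delta_j^{-1/2}$, and $a_j=0$ elsewhere. Then $(M_jw-w)/\delta_j-a_jw\to0$ in $L^2(\gamma)$ for every smooth $w$. Compactness gives a subsequence with $a_j\to a$ in $L^2(\gamma;\mathfrak z)$.

By (3.1), the gradient of any mollification of $a$ is a derivation at each point. Its Hessian is then a $2$-derivation, which vanishes by (c). So $a(n)=a_0+An$ with $A$ a derivation. But now $\delta(e^{-\delta_ja}M_j)=o(\delta_j)$, contrary to minimality.

This proves the lemma with $\delta(M)$ in place of the integral over the ball. Apply it to $M(\cdot/L)$, with $L$ large and fixed, to get $M=ge^{An}$ with $(g,A)$ in a compact set. The last assertion follows because $\mathbf w$ has trivial stabiliser. ∎

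By the ergodic theorem and Egorov's theorem, there is a compact set $X_0$ with $\mu(X_0)\ge\frac12$ and the following property. Let $x_j\in X_0$ and $R_j\to\infty$, and let $n$ be uniform in a ball. Then $(n,e^{R_jn}x_j)$ converges in law to the product of the uniform measure and $\mu$. Moreover $|w|^4$, for $w\in\mathcal D$, and $W_L^4$ are uniformly integrable along this sequence.

For $h,h'\in\mathcal H$, let $D_r(x,h;y,h')$ be the quadratic mean of $\mathbf w(e^{hn}x)-\mathbf w(e^{h'n}y)$ over $|n|\le r$.

**Proposition 3.2.** *Let $\varepsilon$ be small, $x_j,y_j\in X_0$, $R_j\to\infty$, and $h_j,h_j'\to1$ in $\mathcal H$. Suppose that $D_{R_j}(x_j,h_j;y_j,h_j')\le\varepsilon$. Then there are $g\in Z$ and $A\in\operatorname{Lie}\mathcal H$ such that, along a subsequence,*
$$\mathbf w\big(\exp(R_jh_j'e^{-A/R_j}n)\,y_j\big)-\mathbf w\big(g\exp(R_jh_jn)\,x_j\big)\longrightarrow0\quad\text{in }L^2_{loc}(\mathfrak n).$$
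*The distance from $(g,A)$ to $(1,0)$ is at most $\omega(\varepsilon)$, where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* Put $\varpi_j(n)=(e^{R_jh_jn}x_j,e^{R_jh'_jn}y_j)$, and let $n_j$ have law $\gamma$. After extraction and coupling, $(n_j,\varpi_j(n_j))$ converges almost surely to some $(n,\varpi)$. The law $\lambda_n$ of $\varpi$ given $n$ is an $N$-invariant self-joining. Let $M_\varpi$ be the operator of the ergodic component of $\lambda_n$ containing $\varpi$. Fix $w\in\mathcal D$ and set
$$F_j(n_j)=\mathbb E[M_\varpi w\mid n_j].$$

For $q(x,y)=w_1(y)\overline{w_2(x)}$ with $w_1,w_2\in\mathcal D$, let $q_r$ be its average under the ball of radius $r$ in $\mathfrak n$. Uniform integrability and the ergodic theorem give
$$q_r(\varpi_j(n_j))-\langle M_\varpi w_1,w_2\rangle\longrightarrow0\tag{3.2}$$
in $L^2$ on $\{|n_j|\le L\}$, as $j\to\infty$ and then $r\to\infty$. The first term is a function of $n_j$. So (3.2) remains true when the second term is conditioned on $n_j$.

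**Conservation laws.** Let $p\in\mathcal I$ and $w'\in\mathcal D$. The ideal $\mathcal I$ is stable under $\mathcal H$ and under adjoints. So $w(e^{h_j'n}y_j)$ is annihilated by $p(\partial_n)$, and $w'(e^{h_jn}x_j)$ by its adjoint.

Green's identity gives a divergence-free vector field, sesquilinear in the derivatives of these two functions. When $h_j=h'_j=1$, the mean of its $i$-th component under a joining is $\langle Mw,(\partial_ip)^*w'\rangle$. Average this field over balls of radius $r$ and use (3.2). We find that the field
$$\big(\langle F_j(n),(\partial_ip)^*w'\rangle\big)_i$$
is within $o(1)$, in $L^2_{loc}$, of a divergence-free field.

**Velocity averaging** (compare [Ge]). For a cutoff $\chi$, it follows that
$$\lim_{K\to\infty}\limsup_j\int_{|\eta|>K}\big|\langle\widehat{\chi F_j}(\eta),(\partial_{\eta/|\eta|}p)^*w'\rangle\big|^2d\eta=0 .$$
By (a), for each unit $\eta$ the vectors $(\partial_\eta p)^*w'$ span a dense subspace of $\mathcal W$. A given $w''$ can thus be approximated, to any accuracy, by fixed finite combinations of them on each of finitely many cones covering $\mathfrak n^*$.

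Since $F_j$ is bounded, $\langle F_j,w''\rangle$ is therefore precompact in $L^2_{loc}$. With (3.2), this shows that $M_\varpi$ is a function $M(n)$ of $n$ alone. The conservation laws give $M\in\mathcal M$.

**Conclusion.** By Lemma 3.1, $M(n)=ge^{An}$, so $\lambda_n$ is the graph of $ge^{An}$. For $a\in\mathfrak k$ we have $\varpi_j(n+a)=e^{R_ja}\varpi_j(n)$, and $e^{R_ja}$ stays in a compact subset of $\overline N$. Hence $\lambda_{n+a}=\lambda_n$, and $A|_{\mathfrak k}=0$.

We now have $\mathbf w(e^{R_jh_j'n}y_j)-\mathbf w(ge^{(A+R_jh_j)n}x_j)\to0$ in $L^2_{loc}$. Replace $n$ by $e^{-A/R_j}n$, and note that $(A+R_jh_j)e^{-A/R_j}=R_jh_j+o(1)$. ∎

### 3.2. Counting patterns

**Proposition 3.3.** *Given $\varepsilon,\kappa>0$, there are $R_0$ and $C$ such that the following holds for all $R\ge R_0$. There are a measurable map $h:X_0\to\mathcal H$ with $|h-1|\le\varepsilon$, and a measurable partition of $X_0$ into at most $CR^\kappa$ classes, such that*
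$$D_r(x,h(x);y,h(y))\le\varepsilon\qquad(R_0\le r\le R)$$
*whenever $x,y$ lie in the same class.*

*Proof.* Choose $\varepsilon'$ small, then $K$ large, then $R_0$ large. Put $r_i=K^iR_0$. We construct classes and maps $h$ with $D_{r_i}\le\varepsilon'$ by induction. For $i=0$, take $h=1$ and use the compactness of $X_0$.

At step $i$, fix a point $x$ in each class. By Proposition 3.2 and an argument by contradiction, each $y$ in the class has a pair $(g,A)$ with the following property. After $h(y)$ is replaced by $h(y)e^{-A/r_i}$, the function $\mathbf w(e^{h(y)n}y)$ is within $\varepsilon'/3$ of the fixed model $\mathbf w(ge^{h(x)n}x)$, in quadratic mean on every ball of radius in $[r_i,Kr_i]$. The proposition applies at every step because the corrections to $h$ add up to $O(1/R_0)$. Taking $(g,A)$ in a finite net ensures measurability.

Subdivide the class according to the value of $g$, up to a small multiple of $\varepsilon'$. By the bound on $W_L$, two points of one piece satisfy $D_r\le\varepsilon'$ for $r_i\le r\le r_{i+1}$. The number of pieces depends on $\varepsilon'$ but not on $K$, so it is at most $K^\kappa$.

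Finally, the correction at step $i$ changes $D_r$, for $r\le r_i$, by at most $C\omega(\varepsilon')r/r_i$. These changes add up to at most $C\omega(\varepsilon')$. ∎

### 3.3. End of the proof

We use commutators, as in the proof of Bieberbach's theorem.

Apply Proposition 3.3 with $\varepsilon=1/j$ and $\kappa=1/(2j)$. We get numbers $R=R_j\ge j^2$ and partitions into at most $R$ classes, valid for $R\le r\le R^j$. Subdivide them according to $h(x)$, up to $1/R$. This gives at most $R^D$ cells, with $D$ fixed.

**Choice of a point.** By Proposition 2.3, there is $C_1$ such that $\|e^s\mathbf w-\mathbf w\|\ge\varepsilon_1$ whenever $|\mathrm ps|\ge C_1$. For $L\ge1$, put $\rho=L^{(l+1)/\alpha}$ and
$$B_L=\big\{y:\ A_\rho(|e^s\mathbf w-\mathbf w|^2)(y)\le\varepsilon_1^2/2\ \text{ for some $s$ with }C_1\le|\mathrm ps|\le L\big\}.$$
By (2.2) and Sobolev's inequality on $\overline N$, we have $\mu(B_L)\le CL^l\rho^{-\alpha}=C/L$.

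For large $j$, there is $x=x_j\in X_0$ such that, for $L=R,R^2,\dots,R^j$:

(i) the $t\in\mathfrak n$ for which $e^tx$ lies in the cell of $x$ have density at least $R^{-D-1}$ in $\{|t|\le L\}$;

(ii) the $n$ for which $e^nx\in B_L$ have density at most $\frac14$ in every ball centred at $0$.

Indeed, tiling $\mathfrak n$ by cubes of diameter $L$ shows that (i) fails on a subset of measure $\le CR^{-D-1}$ of each cell. Property (ii) follows from the maximal ergodic inequality. The total exceptional measure is $O(j/R)$.

**Symmetries of its orbit.** From now on, all statements are understood along a free ultrafilter in $j$. Let $\mathbb K$ be the field of real sequences which are $O(R^b)$ for some $b$, modulo those which are $O(R^{-b})$ for all $b$.

Let $\Gamma$ be the set of sequences of affine maps $\phi(n)=hn+t$, with $h\in\mathcal H$ and $h-1=O(1/R)$, which have an *exponent*. This means an integer $b\ge1$ such that $|t|\le R^b$ and, for all $b'$,
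$$\sup_{R^b\le r\le R^{b'}}\ \operatorname*{mean}_{|n|\le r}\,|\mathbf w(e^{\phi(n)}x)-\mathbf w(e^nx)|^2\longrightarrow0 .\tag{3.3}$$
Then $\Gamma$ is a group, and every word in elements of exponent $b$ has exponent $b+1$. For $L=R^b$, each $t$ as in (i) is the translation part of an element of $\Gamma$, with $h=h(e^tx)h(x)^{-1}$.

**Lemma 3.4.** *Let $(h,t)\in\Gamma$ have exponent $b$, and let $\rho$ correspond to $L=R^{b+1}$. If $|\bar h-1|\le1/(R\rho)$, then $\bar h=1$ in $GL_l(\mathbb K)$ and $|\mathrm pt|\le2C_1$.*

*Proof.* Suppose not, and put $s(n)=(h-1)n+t$. Take $r=L/(2|\bar h-1|)$ if $\bar h\ne1$ in $GL_l(\mathbb K)$, and $r=L\rho$ otherwise. In both cases (3.3) applies at radius $r$, and $\rho=o(r)$. Also $C_1\le|\mathrm ps(n)|\le L$ for all but $o(1)$ of the ball $|n|\le r$.

By (2.6), $s$ varies by $O(1/R)$ on discs of radius $\rho$ parallel to $\mathfrak t$. So (3.3) and the bound on the derivatives of $\mathbf w$ give
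$$\operatorname*{mean}_{|n|\le r}\ A_\rho(|e^{s(n)}\mathbf w-\mathbf w|^2)(e^nx)\longrightarrow0 .$$
This contradicts (ii). ∎

Let $\bar\Gamma\subset GL_l(\mathbb K)$ be the group of the $\bar h$. A commutator of weight $m$ has $h-1=O(R^{-m})$. By Lemma 3.4, every finitely generated subgroup of $\bar\Gamma$ is therefore nilpotent.

Suppose that $\bar\Gamma\neq1$. Choose finitely many elements with the same linear span as $\bar\Gamma$, one of them nontrivial. The group they generate has a central element $\bar h_0\ne1$, which is then central in $\bar\Gamma$. Lift it to $(h_0,t_0)\in\Gamma$. For every $(h,t)\in\Gamma$, Lemma 3.4 applied to the commutator gives
$$|(\bar h_0-1)\mathrm pt-(\bar h-1)\mathrm pt_0|\le C .$$
So all translation parts lie in a slab whose width is a fixed power of $R$. This contradicts (i) when $L$ is a large power of $R$.

Hence $\bar\Gamma=1$. Then Lemma 3.4 bounds every $|\mathrm pt|$ by $2C_1$, which contradicts (i) again. Theorem 1.3 is proved. ∎

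## 4. Magnetic eigenfunctions

Put $\eta_\pm=-i(X_1\pm iX_2)$. Let $\Omega$ be the Casimir operator, which equals $H_m-m^2$ on weight $m$. If $q$ has weight $m$ and $\Omega q=\Lambda q$, then $\eta_\pm q$ has weight $m\pm1$, and
$$\|\eta_\pm q\|^2=(m(m\pm1)+\Lambda)\|q\|^2.\tag{4.1}$$

Write $E_k-k^2=\nu(1-\nu)$ with $\frac12\le\operatorname{Re}\nu<1$. The function $u_k$ generates an irreducible representation of the principal or complementary series. We realise it on the circle by
$$\pi(s)\varphi=|(s^{-1})'|^\nu\,\varphi\circ s^{-1}.$$
Let $\iota$ be the intertwiner into $C^\infty(Y)$ with $\iota e_k=u_k$, where $e_m=e^{im\theta}$.

We have $\eta_\pm e_m=(m\pm\nu)e_{m\pm1}$, so $\|\iota e_m\|\asymp1$ for $m\asymp k$. For $a-k$ bounded, let $f_a$ be the unit vectors determined by
$$f_k=u_k,\qquad\eta_+f_a=c_af_{a+1},\qquad\eta_-f_{a+1}=c_af_a,\qquad c_a=\sqrt{a(a+1)+\nu(1-\nu)} .$$
Then $f_a=(1+o(1))\,\iota e_a$ and $c_a-c_b=a-b+o(1)$.

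### 4.1. An $L^4$ bound

**Lemma 4.1.** *If $c$ is small, then $\|\iota e_m\|_4\le C$ for $|m-k|\le k/2$. For each small $\delta$, there is a smooth $\chi=\chi_k$, with $0\le\chi\le1$ and derivatives bounded uniformly in $k$, such that*
$$\|\iota(\chi e_k)\|_4^4\le C\delta^2+o(1).$$
*It equals $1$ on an arc of length $\delta/C$ and is supported in an arc of length $C\delta$.*

*Proof.* For small $z\in\mathbb R^2$ put $s_z=\exp(z_1X_1+z_2X_2)$. Then $\pi(s_z)e_k=a(z,\theta)e^{ik\Phi(z,\theta)}$, where the oscillation due to $\operatorname{Im}\nu$ is included in $\Phi$. We have $\partial_\theta\Phi\approx1$, and $\theta\mapsto\nabla_z\Phi$ is close to a parametrisation of the unit circle. So (A.1) holds.

Let $\zeta$ be a cutoff equal to $1$ near $[\frac34,\frac54]$. For a fixed bump $\chi_0$, up to $O(k^{-\infty})$,
$$\iota\big(\chi_0\pi(s_z)e_k\big)(g)=S_k(\chi_0f)(z),\qquad f(\theta)=\frac1{2\pi\sqrt k}\sum_m\zeta(m/k)\,\iota e_m(g)\,e^{-im\theta}.$$

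We check (A.2) with $\alpha=1$, uniformly in $g$. Let $\ell\ge k^{-1/2}$ and $\ell'=\max(\ell,k^{-c})$. A smooth localisation of $f$ to a frequency interval of length $C\ell'k$ has the form $\sqrt{\ell'}\,\iota v(gr_{-\theta})$. Here the Fourier coefficients of $v$ are $(\ell'k)^{-1/2}$ times a bump of width $\ell'k$, so $\|\iota v\|\le C$.

Let $Y_\pm$ and $Y_0$ be the elements of $\mathfrak{sl}_2$ with vector fields $(1\pm\cos\theta)\partial_\theta$ and $\sin\theta\,\partial_\theta$. Choose $s\in\exp\mathbb RY_0$ with $\operatorname{Ad}_sY_\pm=k^{\mp1}Y_\pm$, and put $F=\iota(\pi(s^{-1})v)$.

On Fourier coefficients, $\sin\theta$ and $1-\cos\theta$ act as first and second differences. So each of $k^{-1}Y_+$, $Y_0$ and $kY_-$ maps $v$ to $O(k^{3c})$ times a vector of the same form. Every fixed Sobolev norm of $F$ is therefore $k^{O(c)}$. Moreover
$$\iota v(gr_\theta)=F\big(gs\exp(\tfrac{k\theta}2(Y_++k^{-2}Y_-))\big).$$
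Pieces of length $k^{1/4}$ of this curve stay within $O(k^{-1})$ of horocycles.

By Burger's theorem [Bu], the mean of $|F|^2$ on a horocycle of length $\tau$ is $\int|F|^2+O(\tau^{-\kappa}\||F|^2\|_{H^3})$, with $\kappa>0$ depending on the surface. For small $c$, the mean of $|\iota v(gr_\theta)|^2$ on every arc of length $\ell$ is thus bounded.

Since $\ell\ell'k\ge k^{1/3}$, the frequency localisation gives (A.2) with right side $C\ell\ell'$. Taking $\ell'=1$ also gives $\int_I|f|^2\le C|I|$ for fixed arcs $I$.

By Lemma A.1, $\int|\iota(\chi_0\pi(s_z)e_k)(g)|^4dz\le C\delta^2+o(1)$ when $\chi_0$ has width $\delta$. Integrate in $g$, select a suitable $z$, and take $\chi=\chi_0\circ s_z$. A partition of unity gives the bound on $\iota e_k$, and the same proof applies to $\iota e_m$. ∎

### 4.2. Local covariances

Let $\varepsilon_k\to0$ be arbitrary. Let $P$ and $P'$ be the spectral projections of $\Omega$ on $\{\Omega\le\varepsilon_k^2k^2\}$ and $\{\Omega+4k^2\le\varepsilon_k^2k^2\}$.

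**Lemma 4.2.** *For fixed $a-k$ and $b-k$, we have $P(f_a\bar f_b)\to\delta_{ab}$ and $P'(f_af_b)\to0$ in $L^2(Y)$.*

*Proof.* The argument is in the spirit of the Guillemin–Kazhdan identity [GK]. All the products are bounded in $L^2$, by Lemma 4.1. Leibniz' rule gives
$$\eta_+(f_a\bar f_b)=c_af_{a+1}\bar f_b-c_{b-1}f_a\bar f_{b-1},\qquad\eta_+(f_af_b)=c_af_{a+1}f_b+c_bf_af_{b+1},\tag{4.2}$$
$$\eta_+(f_a\bar f_b)+\eta_-(f_{a+1}\bar f_{b-1})=(c_a-c_{b-1})(f_{a+1}\bar f_b+f_a\bar f_{b-1}),\tag{4.3}$$
$$\eta_+(f_af_b)-\eta_-(f_{a+1}f_{b+1})=(c_a-c_b)(f_{a+1}f_b-f_af_{b+1}).\tag{4.4}$$

Put $x_m=P(f_{k+m}\bar f_k)$ and $x'_m=P'(f_{k+m}f_k)$. After projection, the left sides of (4.2) are $o(k)$. Hence
$$P(f_{k+i}\bar f_{k+j})=x_{i-j}+o(1),\qquad P'(f_{k+i}f_{k+j})=(-1)^jx'_{i+j}+o(1).$$

Let $U=\iota(\chi e_k)$. The component of weight $m$ of $P|U|^2$ is $\widehat{\chi^2}(m)x_m+o(1)$. The component of weight $2k+m$ of $P'(U\cdot U(\cdot\,r_\pi))$ is $\pm\widehat{\chi^2}(m)x'_m+o(1)$. Since $|\widehat{\chi^2}(m)|\ge\delta/C$ for $|m|\le1/(C\delta)$, Lemma 4.1 gives
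$$\limsup_k\sum_{|m|\le J}(\|x_m\|^2+\|x'_m\|^2)\le C\quad\text{for every }J.\tag{4.5}$$

**The products $f_af_b$.** Let $z_j=P'(f_{a+j}f_{b+j})$ and $m=a+b$. Consider an eigenvalue $\Lambda$ of $\Omega$ which occurs in weight $m$, and put $\beta_i=i(i+1)+\Lambda$. By (4.1), $\beta_{m-1}\ge0$. Therefore
$$\beta_{m+2j}\ge2m(2j+1),\qquad\frac{\beta_{m+2j+1}}{\beta_{m+2j}}\le1+\frac{1+o(1)}{2j+1}.$$
By (4.4), $\eta_+z_j-\eta_-z_{j+1}$ is bounded in $L^2$. Applying (4.1) on each of these eigenspaces yields
$$\|z_j\|^2\ge C^{-1}(1+j)^{-1/2}\|z_0\|^2-o(1).$$
With (4.5), this forces $z_0\to0$.

**The products $f_a\bar f_b$.** Let $z_j$ now be the part of $P(f_{a+j}\bar f_{b-j})$ in $\{\Omega\ge\Lambda_0\}$. By (4.1) and (4.3), $\|z_j\|=\|z_0\|+O_j(\Lambda_0^{-1/2})$. By (4.5), $\limsup_k\|z_0\|$ tends to $0$ as $\Lambda_0\to\infty$. So each sequence $x_m$ is precompact.

Let $(q_m)$ be a limit point. Then $q=\sum q_m$ belongs to $L^2$ by (4.5), and (4.3) gives $\eta_+q_{m-1}+\eta_-q_{m+1}=2mq_m$. This says that $Y_-q=0$. The horocycle flow is ergodic, so $q=1$. ∎

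### 4.3. Proof of Theorem 1.1

Let $U_k$ be the field in the theorem. For $j\ge0$,
$$(-i\partial_1\pm\partial_2)^jU_k(y)=f_{k\pm j}(g\exp(y\cdot X/k))+o(1)\quad\text{in }L^4 .$$
So the $U_k$ are tight in $C^\infty$, and every limit $U$ is a stationary solution of the Helmholtz equation. Denote the corresponding derivatives of $U$ by $U^{(\pm j)}$.

Let $q$ be $f_a\bar f_b-\delta_{ab}$ or $f_af_b$. Since $\varepsilon_k$ was arbitrary in Lemma 4.2, the projection of $q$ defined with a fixed small $\varepsilon$ is small for large $k$. Inverting $-X_1^2-X_2^2$ on the rest of $q$, we write that rest as $k^{-1}(X_1q_1+X_2q_2)$. Here $\|q_i\|\le C/\varepsilon$, and the first derivatives of $q_i$ are $O_\varepsilon(k)$ in $L^2$. A smooth average of this expression over $g\exp(y\cdot X/k)$, $|y|\le r$, has norm $O(1/(\varepsilon r))+o(1)$.

Let $k\to\infty$, then $r\to\infty$, then $\varepsilon\to0$. Almost every ergodic component of $U$ satisfies
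$$\mathbb E\,U^{(i)}\overline{U^{(j)}}=\delta_{ij},\qquad\mathbb E\,U^{(i)}U^{(j)}=0 .$$
Its spectral measure is thus uniform on the circle, and its second moments are those of $\Psi$. By Theorem 1.3, it has the law of $\Psi$. ∎

## 5. Proof of Theorem 1.2

Orbits of small angular momentum pass close to the origin and close to the edge of the allowed disc. A sup norm bound near the edge prevents concentration on narrow beams. This makes the function Gaussian near the origin, and hence unbounded.

### 5.1. Radial asymptotics

Put $h=1/\lambda_n$ and rescale the equation to $(-h^2\Delta+r^2-1)\varphi=0$. Suppose that, for a sequence $h\to0$, the eigenspace has an orthonormal basis bounded by a fixed constant. Set
$$L=h^{1/100},\qquad\lambda=L/h .$$

The eigenspace is spanned by functions $r^{-1/2}y_m(r)e^{im\vartheta}$, where $|m|\le n$, $m\equiv n\bmod2$, and $y_m$ is real with $\int y_m^2=1$. Let $\zeta\ne0$ be a smooth function supported in $[1,2]$. The operator $\zeta(D_\vartheta/\lambda)$ is uniformly bounded on $L^\infty$. On the eigenspace, its squared Hilbert–Schmidt norm is $\asymp\lambda$. Applying it to a suitable basis element gives
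$$u=\sum_{\lambda\le m\le2\lambda}a_mr^{-1/2}y_m(r)e^{im\vartheta},\qquad\|u\|_\infty\le C,\qquad C^{-1}L\le\sum|a_m|^2\le C.\tag{5.1}$$

Write $\xi=m/\lambda$ and
$$p(r,\xi)=\sqrt{1-r^2-L^2\xi^2/r^2},\qquad S(r,\xi)=\int_{3L}^rp\,dr .$$
Then $y_m''+(h^{-2}p^2+(2r)^{-2})y_m=0$. Consider the interval which starts at $3L$ and ends near $r=1$, where $p^2=L^6$. On it, the Liouville–Green theorem [Ol, Chapter 6] gives
$$p^{1/2}y_m=\gamma_me^{iS/h}+\bar\gamma_me^{-iS/h}+O(h^{0.9}|\gamma_m|),\tag{5.2}$$
because its error control integral is
$$h\int\big(|p^{-1/2}(p^{-1/2})''|+r^{-2}p^{-1}\big)dr=O(hL^{-9}).$$

The moments of Laguerre functions give $\int r^2(1-r^2)y_m^2\to\frac18$. So a fixed proportion of the mass of $y_m$ lies in a compact subinterval of $(0,1)$, and $|\gamma_m|\asymp1$. Put
$$\psi=L^{-1/2}\sum a_m\gamma_me^{im\vartheta}.$$

### 5.2. The constraint from the turning circle

**Lemma 5.1.** *Let $\chi$ be a bump of width $\ell\in[\lambda^{-1/2},1]$, supported in $[\frac12,\frac52]$. On every interval of length $w(\ell)=\max(\ell,\lambda^{-0.49})$,*
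$$\int|\chi(D/\lambda)\psi|^2d\vartheta\le C\ell\,(\ell^{1/2}+h^{1/100}).$$

*Proof.* Let $\ell'=\max(\ell,L^4)$ and $\xi_0\in\operatorname{supp}\chi$. Choose $r_1$ near $1$ so that $p_0=p(r_1,\xi_0)$ satisfies $p_0^2=AL^2\ell'$, with $A$ a large constant. Put $r_2=r_1-\pi h/(2p_0)$ and $p_i=p(r_i,\xi)$.

Near the support of $\chi$, the ratios $p_i/p_0$ are close to $1$, and $\beta=(S(r_1,\xi)-S(r_2,\xi))/h$ is close to $\pi/2$. Their $j$-th derivatives in $\xi$ are $O(\ell'^{-j})$. By (5.2),
$$2i\sin\beta\ \gamma_me^{iS(r_1,\xi)/h}=e^{i\beta}p_1^{1/2}y_m(r_1)-p_2^{1/2}y_m(r_2)+O(h^{0.9}).$$
Bumps define multipliers which are uniformly bounded on $L^\infty$. Put $\phi(\xi)=S(r_1,\xi)/L$. The bound (5.1) at the radii $r_1$ and $r_2$ then gives
$$\|(\chi e^{i\lambda\phi})(D/\lambda)\psi\|_\infty\le C(p_0/L)^{1/2}+Ch^{0.4}\le C\ell'^{1/4}.$$

Next, $|\partial_\xi^jp|\le C\sum_{i=1}^j(L/r)^{2i}p^{1-2i}$. Integrating separately over $r\le\frac34$ and $r\ge\frac34$, we obtain for $j\ge2$
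$$|\phi^{(j)}|\le C+CL^2\ell'^{3/2-j}\le C\ell'^{2-j}.$$

Let $\tilde\chi$ be a bump equal to $1$ on the support of $\chi$. The multiplier $(\tilde\chi e^{-i\lambda\phi})(D/\lambda)$ is bounded on $L^2$. By non-stationary phase, its kernel is negligible outside an interval of length $Cw(\ell)$. So the integral in the lemma is at most $Cw(\ell)\ell'^{1/2}$, which is within the stated bound. ∎

### 5.3. The limit near the origin

Let $z=x/L$ have polar coordinates $(\rho,\vartheta)$, with $3\le\rho\le4$. By (5.2), $u(Lz)=u^++u^-+O(h^{0.4})$, where
$$u^+=\big((\rho p)^{-1/2}e^{iS(L\rho,\cdot)/h}\big)(D/\lambda)\,\psi .$$
The term $u^-$ involves $\bar\gamma_m$ and $-S$, and is treated in the same way.

The kernel of this multiplier is negligible outside a bounded interval. For $0\le\vartheta\le2\pi$, we may therefore replace $\psi$ by $\eta\psi$, where $\eta$ is a fixed cutoff equal to $1$ on a long interval. Up to a negligible error, $u^+=S_\lambda f$ in the notation of the appendix, with
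$$\Phi(z,\xi)=\xi\vartheta+S(L\rho,\xi)/L,\qquad f(\xi)=\frac{\lambda^{1/2}}{2\pi}\widehat{\eta\psi}(\lambda\xi).$$

In the polar frame, $\nabla_z\Phi=(p,\xi/\rho)$. This tends to a regular parametrisation of an arc of the unit circle, so (A.1) holds. The commutator $[\chi(D/\lambda),\eta]$ is $O(1/(\ell\lambda))$ on $L^2$. So Lemma 5.1 gives $\|f\|_2\le C$ and (A.2) with $\alpha=\frac12$.

Split $u^\pm=\sum_Iu_I^\pm$ by a partition of unity of width $\delta$ in $\xi$. By Lemma A.1,
$$\sum_I\|u_I^\pm\|_4^4\le C\delta^{1/2}+o(1).\tag{5.3}$$

Let $z$ be uniform in the annulus. Take a joint limit in law of $z$ and of the fields $y\mapsto u(L(z+y/\lambda))$ and $y\mapsto u_I^\pm(z+y/\lambda)$, for all dyadic $\delta$. These fields are tight, because their derivatives have the same form with other amplitudes. The limits $U$ and $U_I^\pm$ are stationary, and $U$ is bounded. By (5.1), (5.2) and Parseval's identity in $\vartheta$, we have $\mathbb E|U(0)|^2>0$.

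Given $z$, the spectra of the $U_I^\pm$ lie in arcs of the unit circle, and each arc of length $\delta$ meets boundedly many of them. Let $\sigma$ be the spectral measure of $U$ in a random ergodic component. By (5.3) and Jensen's inequality,
$$\mathbb E\,(\sigma\otimes\sigma)\{|\omega-\omega'|\le\delta\}\le C\sum_{I,\pm}\mathbb E|U_I^\pm(0)|^4\le C\delta^{1/2}.$$
So Theorem 1.3 applies to almost every component, with $\alpha=\frac14$. A bounded centred Gaussian variable is zero, which contradicts $\mathbb E|U(0)|^2>0$. ∎

## Appendix A. An $L^4$ estimate for oscillatory integrals

We combine Hörmander's bilinear argument [Ho] with a decomposition into beams, as in Blair–Sogge [BlS]. Let
$$S_\lambda f(z)=\lambda^{1/2}\int e^{i\lambda\Phi(z,\theta)}a(z,\theta)f(\theta)\,d\theta,\qquad z\in\mathbb R^2 .$$
The real phase $\Phi$ and the amplitude $a$ range over bounded subsets of $C^\infty$, and $a$ is supported in a fixed compact set. On this set we assume
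$$|\det(\partial_\theta\nabla_z\Phi,\partial_\theta^2\nabla_z\Phi)|\ge c_0>0.\tag{A.1}$$
A *bump of width $\ell$* is a function supported in an interval of length $C\ell$, with $j$-th derivative $O_j(\ell^{-j})$. Put $w(\ell)=\max(\ell,\lambda^{-0.49})$.

**Lemma A.1.** *Let $\alpha,c>0$ and $\|f\|_2\le C$. Suppose that*
$$\int_\Xi|\widehat{\chi f}|^2\le C\ell\,(\ell^\alpha+\lambda^{-c})\tag{A.2}$$
*for all bumps $\chi$ of width $\ell\in[\lambda^{-1/2},1]$ and all intervals $\Xi$ of length $\lambda w(\ell)$. Let $\chi_0$ be a bump of fixed width $\delta$, and let $I$ be the $C\delta$-neighbourhood of its support. Then*
$$\|S_\lambda(\chi_0f)\|_4^4\le C\delta^\alpha\int_I|f|^2+o(1).$$

*Proof.* We may assume that $\delta$ is small. Let
$$BF(z)=\lambda\iint e^{i\lambda(\Phi(z,\theta)+\Phi(z,\theta'))}a(z,\theta)a(z,\theta')F(\theta,\theta')\,d\theta\,d\theta' .$$
The phase is a smooth function of $s=\theta+\theta'$ and $t=(\theta-\theta')^2$. By (A.1), it is nondegenerate in these variables. So on $I\times I$ the kernel of $B^*B$ is
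$$O\big(\lambda^2(1+\lambda|s-s_1|+\lambda|t-t_1|)^{-4}\big).$$
Schur's test gives
$$\|BF\|_2^2\le C\iint\frac{|F(\theta,\theta')|^2}{|\theta-\theta'|+\lambda^{-1/2}}\,d\theta\,d\theta'.\tag{A.3}$$

We have $(S_\lambda\chi_0f)^2=B(\chi_0f\otimes\chi_0f)$. Decompose smoothly according to $|\theta-\theta'|+\lambda^{-1/2}\asymp\ell$, with $\ell\le C\delta$ dyadic. For each $\ell$, insert a partition of unity $(\chi_J)$ of width $\ell$ in both variables. Each term is $\chi_Jf\otimes\chi_{J'}f$ times a cutoff at scale $\ell$, and $J,J'$ are at distance $O(\ell)$.

Expand $\chi_Jf\otimes\chi_{J'}f$ in frequencies $(\tau,\tau')$. On the support of the cutoff, $\partial_\theta\Phi$ varies by $O(\ell)$, and $\lambda\ell w(\ell)\ge\lambda^{0.01}$. So integration by parts in $\theta$ or $\theta'$ shows that the region $|\tau-\tau'|\ge C\lambda w(\ell)$ contributes $O(\lambda^{-\infty})$.

By (A.2), what remains of the term has squared $L^2$ norm at most $C\ell(\ell^\alpha+\lambda^{-c})\|\chi_Jf\|_2^2$. For fixed $\ell$, the cutoffs have bounded overlap. Hence (A.3) gives
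$$\|S_\lambda(\chi_0f)\|_4^2\le C\sum_\ell(\ell^\alpha+\lambda^{-c})^{1/2}\|f\|_{L^2(I)}+o(1).$$
There are $O(\log\lambda)$ values of $\ell$, and the lemma follows. ∎
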